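\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,dsfont,times}

\def\R{\mathbb{R}}
\def\H{\mathscr{H}}
\def\cD{\mathscr{D}}
\def\bG{\mathbb{G}}
\def\W{\mathbb{W}}
\def\bX{\mathbb{X}}
\def\bF{\mathbb{F}}
\def\1{\mathds{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Gromov--Wasserstein Distance and the Rectifiability of Metric Measure Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the flatness and the self-similarity of a metric measure space by Gromov--Wasserstein distances between its blow-ups and normed spaces, or between two of its blow-ups. We show that these numbers are square summable over the scales on every rectifiable space. This gives square function characterizations of rectifiability and of uniform rectifiability, in all dimensions and without any ambient space. The main step is a Dorronsoro theorem, with the Euclidean exponent $2$, for Lipschitz maps from $\R^n$ to an arbitrary metric space.

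\medskip
Nous caract\'erisons la rectifiabilit\'e et la rectifiabilit\'e uniforme des espaces m\'etriques mesur\'es par des fonctions d'aire construites avec la distance de Gromov--Wasserstein. L'outil principal est un th\'eor\`eme de Dorronsoro pour les applications lipschitziennes \`a valeurs dans un espace m\'etrique quelconque.

\medskip
Key words/Mots cl\'es. Rectifiability, Metric measure spaces, Square functions, Gromov--Wasserstein distance, Metric differentiation
\end{abstract}

\tableofcontents

\section{Introduction}\label{S1}
\subsection{Statement of Results}

The purpose of this paper is to characterize rectifiable metric measure spaces by a square function built from optimal transport. Our starting point is the work of Azzam, David, and Toro on doubling measures in Euclidean space. They used the $L^1$ Wasserstein distance to compare a blow-up of the measure either with flat measures \cite{ADT1} or with another blow-up at a comparable scale \cite{ADT2}. They proved that Dini conditions on the resulting numbers yield a decomposition into rectifiable pieces. For the distance to flat measures, the right condition turned out to be square summability. It characterizes uniform rectifiability \cite{To09}, it is necessary for rectifiability \cite{To15}, and it is sufficient when the measure is doubling \cite{ATT}.

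All these results concern subsets of a Euclidean space, and the square function estimates come from orthogonality in that space. We show that such estimates hold, with the same exponent, in every metric space.

Throughout, $n\ge1$ is an integer, $(X,d)$ is a complete separable metric space, and $\mu$ is a Borel measure on $X$ that is finite on bounded sets. We denote its support by $\Sigma$, the open balls by $B(x,r)$, and the Lebesgue measure of $A\subset\R^n$ by $|A|$. Since there is no ambient space, we compare measures with the following distance (see \cite{Me,St}).

\begin{definition}\label{t1.1}
For $i=1,2$, let $\bX_i=(X_i,d_i,m_i)$ be a complete separable metric space with a probability measure of bounded support. Their Gromov--Wasserstein distance is
\[
\bG(\bX_1,\bX_2)=\inf_\pi\iint|d_1(y_1,z_1)-d_2(y_2,z_2)|\,d\pi(y_1,y_2)\,d\pi(z_1,z_2),
\]
where $\pi$ ranges over the measures on $X_1\times X_2$ with marginals $m_1$ and $m_2$.
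\end{definition}

The function $\bG$ satisfies the triangle inequality. For two measures on the same space $(Z,d)$, it is controlled by the usual $L^1$ Wasserstein distance $\W_1$:
\begin{equation}\label{1.1}
\bG\big((Z,d,m_1),(Z,d,m_2)\big)\le2\,\W_1(m_1,m_2).
\end{equation}

If $m$ is a finite nonzero measure, we write $\widehat m$ for the probability measure proportional to $m$. Set $\varphi(t)=\max(1-t,0)$. The blow-up of $\mu$ at $x\in\Sigma$ and scale $r>0$ is
\[
\bX^{x,r}=(X,\,d/r,\,\widehat m),\qquad\text{where } m=\varphi\big(d(x,\cdot)/r\big)\,\mu .
\]
For a norm $N$ on $\R^n$, let $\bF_N$ be the blow-up of Lebesgue measure on $(\R^n,N)$; it does not depend on the point or the scale. We estimate flatness and self-similarity by
\begin{equation}\label{1.2}
\alpha(x,r)=\inf_N\bG(\bX^{x,r},\bF_N)
\quad\text{and}\quad
\gamma(x,r)=\bG(\bX^{x,r},\bX^{x,2r}).
\end{equation}
These are intrinsic versions of the numbers of \cite{ADT1} and \cite{ADT2} respectively. They are continuous on $\Sigma\times(0,\infty)$ and bounded by $2$.

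We say that $\mu$ is \emph{$n$-rectifiable} if $\mu\ll\H^n$ and $\mu$ is carried by countably many Lipschitz images of subsets of $\R^n$. A \emph{tangent space} of $\mu$ at $x$ is a limit $(Y,d_Y,\nu,y)$ of the spaces $(X,d/r_j,\mu/\mu(B(x,r_j)),x)$ along a sequence $r_j\to0$. This means that all these spaces embed isometrically in one complete separable space, where the base points converge and the measures converge against bounded continuous functions of bounded support. We always take $Y$ to be the support of $\nu$. We shall use the density condition
\begin{equation}\label{1.3}
0<\liminf_{r\to0}r^{-n}\mu(B(x,r))\le\limsup_{r\to0}r^{-n}\mu(B(x,r))<\infty .
\end{equation}

\begin{theorem}\label{t1.2}
The following conditions are equivalent.
\begin{itemize}
\item[(a)] $\mu$ is $n$-rectifiable.
\item[(b)] For $\mu$-almost every $x$, \eqref{1.3} holds and $\displaystyle\int_0^1\alpha(x,r)^2\,\frac{dr}r<\infty$.
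\item[(c)] For $\mu$-almost every $x$, \eqref{1.3} holds, $\displaystyle\int_0^1\gamma(x,r)^2\,\frac{dr}r<\infty$, and every tangent space at $x$ has topological dimension $n$.
\end{itemize}
\end{theorem}

There is also a quantitative statement. We call $(X,d,\mu)$ \emph{Ahlfors regular} if $C_0^{-1}r^n\le\mu(B(x,r))\le C_0r^n$ for $x\in X$ and $0<r<\diam X$. Such a space is \emph{uniformly rectifiable} if there are $L,\theta>0$ such that every ball $B(x,r)$, $0<r<\diam X$, contains an $L$-Lipschitz image of a subset of $B(0,r)\subset\R^n$ whose measure is at least $\theta r^n$.

Let $\xi(x,r)$ be the infimum of the $\varepsilon>0$ for which there are a norm $N$ on $\R^n$ and a map $B(x,r)\to B_N(0,r)$ that changes distances by at most $\varepsilon r$ and has $\varepsilon r$-dense image. This is a Gromov--Hausdorff flatness number.

\begin{theorem}\label{t1.3}
An Ahlfors regular space $(X,d,\mu)$ is uniformly rectifiable if and only if there is a constant $C$ such that
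\begin{equation}\label{1.4}
\int_{B(x_0,R)}\int_0^R\alpha(x,r)^2\,\frac{dr}r\,d\mu(x)\le CR^n
\end{equation}
for $x_0\in X$ and $0<R<\diam X$. In this case \eqref{1.4} also holds with $\alpha^2$ replaced by $\gamma^2$ or by $\xi^{8n+6}$.
\end{theorem}

Both theorems rest on the next one. We write $\ell(Q)$ for the side length of a cube $Q$.

\begin{theorem}\label{t1.4}
Let $f$ be a $1$-Lipschitz map from $\R^n$ to a metric space. To each cube $Q$ we can associate a seminorm $N_Q\le|\cdot|$ on $\R^n$ in such a way that the numbers
\[
\beta(Q)=\frac1{\ell(Q)}\Big(\fint_Q\fint_Q\big|d(f(y),f(z))-N_Q(z-y)\big|^2\,dy\,dz\Big)^{1/2}
\]
satisfy
\begin{equation}\label{1.5}
\sum_{Q}\beta(Q)^2\,|Q|\le C\,|Q_0|
\end{equation}
for every cube $Q_0$. The sum is over the dyadic subcubes of $Q_0$, and $C$ depends only on $n$.
\end{theorem}

Let us compare these statements with earlier work. For Euclidean targets, Theorem \ref{t1.4} follows from Dorronsoro's theorem on approximation by affine maps \cite{Do}. The exponent $2$ cannot be lowered: for an increasing function $f:\R\to\R$, $\beta(Q)$ dominates the corresponding number of Dorronsoro. For uniformly convex targets, Hyt\"onen and Naor \cite{HN} obtained affine approximation with an exponent that depends on the target. For general targets there is no affine approximation at all, as the map $t\mapsto\1_{[0,t]}\in L^1$ shows.

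Kirchheim \cite{Ki} proved that approximation by seminorms still holds at almost every point. Azzam and Schul \cite{AS} then proved a \emph{weak} Carleson estimate: the cubes where the error exceeds $\varepsilon$ have total volume at most $C(\varepsilon,n)|Q_0|$. Theorem \ref{t1.4} turns this into a square function estimate, with no assumption on the target.

The situation for spaces is similar. Bate \cite{Ba} characterized rectifiable metric spaces by their tangent spaces. Bate, Hyde, and Schul \cite{BHS} characterized uniformly rectifiable ones by a weak Carleson condition on $\xi$, and Krandel \cite{Kr} obtained weak Carleson conditions for densities and for a metric version of Tolsa's numbers. Summability results in general metric spaces were known for $n=1$, where one can telescope the triangle inequality along a curve; see \cite{Sc07,FV}. As far as we know, there was no square function characterization for $n\ge2$.

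What is new in Theorems \ref{t1.2} and \ref{t1.3} is mainly that the square function conditions are \emph{necessary}. For their sufficiency we reduce to \cite{Ba} and \cite{BHS}, and in case (c) we also use \cite{DL}.

The side conditions in Theorem \ref{t1.2} cannot simply be removed. The space $(\R,|s-t|^{1/2})$ with Lebesgue measure is Ahlfors regular of dimension $2$ and has $\gamma=0$, but it is not $2$-rectifiable. Thus the topological condition in (c) is needed. It replaces the linear structure which, in \cite{ADT2}, forces self-similar tangent measures to be flat.

Next give $[0,1]$ the distance $|s-t|\log(e/|s-t|)$. Lebesgue measure is then doubling and, for $n=1$, satisfies $\alpha(x,r)\le C/\log(1/r)$ at interior points for $r$ small. Yet it vanishes on all sets of finite $\H^1$ measure. So, in contrast with \cite{ATT}, some density condition is needed in (b). We do not know whether a positive and finite upper density is enough, as it is for Jones' square function in Euclidean space \cite{AT}.

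We now describe the proof of Theorem \ref{t1.4}. We take for $N_Q(v)$ the norm of the average over $Q$ of the derivative $\partial_vf$, computed in $\ell^\infty$. These seminorms form a bounded submartingale; monotonicity of this kind was used by Bourgain \cite{Bo}. Its predictable increments are summable, and its martingale increments are square summable. The distance $d(f(y),f(z))$ is close to the integral along $[y,z]$ of the seminorms of a much smaller scale.

The difficulty is that a segment is very thin, so it may see the increments of all the intermediate scales. In Section \ref{S2} we show that the martingale increments are H\"older continuous in the direction $v$. As in the velocity averaging lemmas of \cite{GLPS}, this makes their contribution decay geometrically. In Section \ref{S3} we bound the remaining errors by an exact integration over chords (lines are also used in \cite{Or}, in the Euclidean case). Section \ref{S4} passes from maps to measures. Theorems \ref{t1.2} and \ref{t1.3} are proved in Sections \ref{S5} and \ref{S6}.

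We fix a smooth probability density $\chi$ on $\R^n$ supported in the unit ball, and set $\chi_t(x)=t^{-n}\chi(x/t)$.

\section{A submartingale of seminorms}\label{S2}

In this section and the next, $f$ is as in Theorem \ref{t1.4} and $C$ denotes constants that depend only on $n$. Set $\rho(y,z)=d(f(y),f(z))$. Choose a dense sequence $\{p_i\}$ in $\R^n$ and let $f_i=\rho(\cdot,p_i)$. These functions are $1$-Lipschitz, and
\begin{equation}\label{2.1}
\rho(y,z)=\sup_i|f_i(y)-f_i(z)|.
\end{equation}
For every cube $Q$, define the seminorm
\begin{equation}\label{2.2}
N_Q(v)=\sup_i\Big|\fint_Qv\cdot\nabla f_i\Big|\le|v|.
\end{equation}

Fix $Q_0$. Let $\cD_k$ be the set of its $2^{kn}$ dyadic subcubes of generation $k\ge0$, and let $E_k$ be the operator that averages a function of $x$ over these cubes. Set $N_k(x,v)=N_Q(v)$ for $x\in Q\in\cD_k$, and
\[
D_k=E_kN_{k+1}-N_k,\qquad\Delta_k=N_{k+1}-E_kN_{k+1}.
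\]
By \eqref{2.2}, $N_Q$ is at most the average of the seminorms of the children of $Q$. Hence
\begin{equation}\label{2.3}
N_{k+1}=N_k+D_k+\Delta_k,\quad\text{with } D_k\ge0\text{ and }E_k\Delta_k=0.
\end{equation}
All these functions are homogeneous of degree $1$ in $v$. Let $V$ be the closed ball of radius $\sqrt n$ centered at the origin.

\begin{lemma}\label{t2.1}
For $v,w\in V$,
\begin{align}
\sum_k\int_{Q_0}D_k(x,v)\,dx&\le C|Q_0|,\label{2.4}\\
\sum_k\int_{Q_0}|\Delta_k(x,v)-\Delta_k(x,w)|^2\,dx&\le C|v-w|\,|Q_0|.\label{2.5}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{2.3}, $\int D_k=\int N_{k+1}-\int N_k$. So the sum in \eqref{2.4} telescopes, and is at most $|v||Q_0|$.

Set $Z_k=N_k(\cdot,v)-N_k(\cdot,w)$. Then $|Z_k|\le|v-w|$ by \eqref{2.2}. The functions $Z_k$ and $D_k$ are constant on the cubes of $\cD_k$, so they are orthogonal to $\Delta_k$. Omitting the variable $x$, we get
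\begin{align*}
\int Z_{k+1}^2&=\int|\Delta_k(v)-\Delta_k(w)|^2+\int\big(Z_k+D_k(v)-D_k(w)\big)^2\\
&\ge\int|\Delta_k(v)-\Delta_k(w)|^2+\int Z_k^2-2|v-w|\int\big(D_k(v)+D_k(w)\big).
\end{align*}
Summing over $k$ and using \eqref{2.4} gives \eqref{2.5}.
\end{proof}

For $Q\in\cD_k$ and $l\ge0$, we measure the effect on the segments of $Q$ of the increments that occur $l$ generations later. Set
\begin{align*}
a_l(Q)&=\fint_Q\int_{S^{n-1}}D_{k+l}(x,e)\,de\,dx,\\
b_l(Q)^2&=\frac1{|Q|}\int_V\int_{\R^n}\Big|\int_0^1(\1_Q\Delta_{k+l})\big(y+t\ell(Q)v,\,v\big)\,dt\Big|^2dy\,dv ,
\end{align*}
where $\1_Q$ acts on the first variable. By \eqref{2.4},
\begin{equation}\label{2.6}
\sum_Qa_l(Q)|Q|\le C|Q_0|\quad\text{for every } l\ge0.
\end{equation}
For the $b_l$ we have a geometric gain.

\begin{lemma}\label{t2.2}
For $l\ge0$, $\ \sum_Qb_l(Q)^2|Q|\le C\,2^{-l/(n+1)}|Q_0|$.
\end{lemma}

\begin{proof}
Set $A_vg(y)=\int_0^1g(y+tv)\,dt$; this operator is a contraction of $L^2(\R^n)$. We claim that if $g\in L^2$ has integral zero on each cube of a grid of side $2^{-l}$, then
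\begin{equation}\label{2.7}
\int_V\|A_vg\|_2^2\,dv\le C2^{-l}\|g\|_2^2 .
\end{equation}
Indeed, $A_v$ is a Fourier multiplier whose symbol is bounded by $\min(1,2/|\zeta\cdot v|)$. The integral over $v\in V$ of the square of this bound is at most $C(1+|\zeta|^2)^{-1/2}$. So the left side of \eqref{2.7} is at most $C\|g\|_{H^{-1/2}}^2\le C\|g\|_2\|g\|_{H^{-1}}$. By the Poincar\'e inequality on the cubes of the grid and duality, $\|g\|_{H^{-1}}\le C2^{-l}\|g\|_2$. This proves \eqref{2.7}.

Let $\delta=2^{-l/(n+1)}$. Partition $V$ into at most $C\delta^{-n}$ Borel sets $V_j$ of diameter at most $\delta$, and pick $v_j\in V_j$. For $v\in V_j$, write
\[
\Delta_{k+l}(\cdot,v)=\big[\Delta_{k+l}(\cdot,v)-\Delta_{k+l}(\cdot,v_j)\big]+\Delta_{k+l}(\cdot,v_j).
\]
Rescale $Q\in\cD_k$ to a unit cube. Use the contraction property for the first term and \eqref{2.7} for the second. This gives
\begin{align*}
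b_l(Q)^2|Q|\le{}&2\sum_j\int_{V_j}\int_Q|\Delta_{k+l}(x,v)-\Delta_{k+l}(x,v_j)|^2\,dx\,dv\\
&+C2^{-l}\sum_j\int_Q|\Delta_{k+l}(x,v_j)|^2\,dx .
\end{align*}
Now sum over $Q\in\cD_k$ and over $k$. Apply \eqref{2.5} with $w=v_j$ in the first sum, and with $w=0$ in the second. The total is at most $C(\delta+2^{-l}\delta^{-n})|Q_0|=2C\delta|Q_0|$.
\end{proof}

\section{Lipschitz pseudometrics are close to seminorms}\label{S3}

We now bound $\beta(Q)$ in terms of the numbers of Section \ref{S2}.

\begin{lemma}\label{t3.1}
For every dyadic subcube $Q$ of $Q_0$,
\begin{equation}\label{3.1}
\beta(Q)^2\le C\Big(\sum_{l\ge0}b_l(Q)\Big)^2+C\sum_{l\ge0}2^{-l/(4n+4)}a_l(Q).
\end{equation}
\end{lemma}

\begin{proof}
After rescaling and renumbering the generations, we may assume that $Q$ is a unit cube of generation $0$. We extend $N_l$, $D_l$, and $\Delta_l$ by zero for $x\notin Q$. Set
\[
h(y,z)=\rho(y,z)-N_Q(z-y),
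\]
so that $\beta=\beta(Q)$ is the norm of $h$ in $L^2(Q\times Q)$. We may assume that $\beta>0$.

Let $m\ge2$ be an integer, to be chosen at the end, and set $\lambda=2^{-m}$. Let $P$ be the cube of points of $Q$ at distance at least $\lambda$ from $\partial Q$. Define
\[
F(\cdot,v)=\chi_\lambda*N_{2m}(\cdot,v),\qquad
W(y,z)=\int_0^1F\big(y+t(z-y),\,z-y\big)\,dt .
\]
Thus $W(y,z)$ is the integral of $F(\cdot,e)$ over the segment $[y,z]$, where $e$ is the direction of this segment. In particular, $W$ is additive along lines.

We first check that
\begin{equation}\label{3.2}
\rho(y,z)\le W(y,z)+C_1\lambda\quad\text{for } y,z\in P .
\end{equation}
Let $x\in P$. The function $\kappa=\chi_\lambda(x-\cdot)$ is supported in $Q$. The cubes of generation $2m$ have side $\lambda^2$, so the Poincar\'e inequality gives $\|\kappa-E_{2m}\kappa\|_1\le C\lambda^2\|\nabla\kappa\|_1\le C\lambda$. By \eqref{2.2} on each of these cubes,
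\begin{align*}
|v\cdot\nabla(\chi_\lambda*f_i)(x)|
&\le\Big|\int(E_{2m}\kappa)\,v\cdot\nabla f_i\Big|+C\lambda|v|\\
&\le\int(E_{2m}\kappa)\,N_{2m}(\cdot,v)+C\lambda|v|=F(x,v)+C\lambda|v| .
\end{align*}
Integrate this along $[y,z]$, use $|f_i-\chi_\lambda*f_i|\le\lambda$, and take the supremum over $i$ in \eqref{2.1}. This yields \eqref{3.2}.

Next we show that \eqref{3.2} is almost an equality on average. Consider a line of direction $e\in S^{n-1}$ that meets $P$ along the chord $[p,q]$. If $p,y,z,q$ lie in this order, the triangle inequality, \eqref{3.2}, and the additivity of $W$ give
\begin{align*}
\rho(y,z)&\ge\rho(p,q)-\rho(p,y)-\rho(z,q)\\
&\ge W(y,z)-\big[W(p,q)-\rho(p,q)\big]-2C_1\lambda .
\end{align*}
Together with \eqref{3.2} for the pairs $(y,z)$ and $(p,q)$, this shows that
\begin{equation}\label{3.3}
|W(y,z)-\rho(y,z)|\le W(p,q)-\rho(p,q)+2C_1\lambda .
\end{equation}
We integrate the right side over the lines of direction $e$ that meet $P$, with respect to Lebesgue measure on $e^\perp$. By Fubini and \eqref{2.3},
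\[
\int W(p,q)=\int_PF(x,e)\,dx\le\int_QN_{2m}(x,e)\,dx=N_Q(e)+\sum_{l<2m}\int_QD_l(x,e)\,dx .
\]
Notice that the martingale increments have disappeared. On the other hand,
\[
\int\rho(p,q)\ge\sup_i\Big|\int\big(f_i(q)-f_i(p)\big)\Big|=\sup_i\Big|\int_Pe\cdot\nabla f_i\Big|\ge N_Q(e)-C\lambda .
\]
Writing $z-y$ in polar coordinates, we deduce from \eqref{3.3} that
\begin{equation}\label{3.4}
\int_P\int_P|W-\rho|\le C\sum_{l<2m}a_l(Q)+C\lambda .
\end{equation}

By \eqref{2.3}, on $P\times P$ we have $W(y,z)=N_Q(z-y)+M(y,z)+U(y,z)$. Here $M$ and $U$ are defined like $W$, with $N_{2m}$ replaced by $\sum_{l<2m}\Delta_l$ and $\sum_{l<2m}D_l$ respectively. Use the variables $y$ and $v=z-y\in V$. Convolution with $\chi_\lambda$ commutes with the averages over segments and contracts $L^1$ and $L^2$, so
\begin{equation}\label{3.5}
\|M\|_{L^2(P\times P)}\le\sum_lb_l(Q),\qquad
\|U\|_{L^1(P\times P)}\le C\sum_{l<2m}a_l(Q).
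\end{equation}

Now $h=M+U+(\rho-W)$ on $P\times P$. The rest of $Q\times Q$ has measure at most $C\lambda$, and $|h|\le\sqrt n$. Multiply by $h$ and integrate; by \eqref{3.4} and \eqref{3.5},
\begin{equation}\label{3.6}
\beta^2\le\beta\sum_lb_l(Q)+C\|h\|_{L^\infty(Q\times Q)}\sum_{l<2m}a_l(Q)+C_22^{-m}.
\end{equation}
Choose for $m$ the smallest integer $m\ge2$ such that $C_22^{-m}\le\beta^2/2$. Then $\beta^2\le C2^{-m}$, by minimality if $m>2$ and trivially if $m=2$. Since $h$ is bounded and $C$-Lipschitz on the $2n$-dimensional cube $Q\times Q$, we have $\|h\|_\infty^{2n+2}\le C\beta^2$. Hence
\[
\|h\|_\infty\le C2^{-m/(2n+2)}\le C2^{-l/(4n+4)}\quad\text{for } l<2m .
\]
Insert this in \eqref{3.6}, bound the first term by $\beta^2/4+(\sum_lb_l(Q))^2$, and absorb the multiples of $\beta^2$. We obtain \eqref{3.1}.
\end{proof}

Theorem \ref{t1.4} follows. Multiply \eqref{3.1} by $|Q|$ and sum over $Q$. The second term contributes at most $C|Q_0|$, by \eqref{2.6}. For the first one, Minkowski's inequality and Lemma \ref{t2.2} give
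\[
\Big(\sum_Q|Q|\Big(\sum_lb_l(Q)\Big)^2\Big)^{1/2}\le C\sum_l2^{-l/(2n+2)}|Q_0|^{1/2}\le C|Q_0|^{1/2}.
\]

We shall need a continuous form of \eqref{1.5}. Let $Q(x,r)$ be the cube with center $x$, side $r$, and faces parallel to the axes. Then for $R>0$,
\begin{equation}\label{3.7}
\int_0^R\int_{B(0,R)}\beta(Q(x,r))^2\,dx\,\frac{dr}r\le CR^n .
\end{equation}
To see this, apply \eqref{1.5} to $Q_0=Q(x',R')$ and integrate against $dx'\,dR'/R'$ over $x'\in Q(0,4R)$ and $R'\in[R,2R]$. As $x'$ varies, the center of any given subcube of $Q_0$ sweeps out a set that contains $B(0,R)$.

\section{Control of the numbers $\alpha$ on bi-Lipschitz pieces}\label{S4}

To treat $\alpha$ and $\gamma$ at the same time, set
\[
\alpha^\sharp(x,r)=\inf_N\big[\bG(\bX^{x,r},\bF_N)+\bG(\bX^{x,2r},\bF_N)\big].
\]
Then $\max(\alpha,\gamma)\le\alpha^\sharp\le4$. The goal of this section is the following weak type estimate.

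\begin{proposition}\label{t4.1}
Let $L\ge1$, let $K\subset B(0,1)\subset\R^n$ be compact, and let $f:K\to X$ be $L$-bi-Lipschitz. Assume that $\mu$ is finite and that $\mu(B(f(a),r))\ge r^n/L$ for $a\in K$ and $0<r\le1$. Then for $t\ge1$,
\[
\Big|\Big\{a\in K\,;\,\int_0^1\alpha^\sharp(f(a),r)^2\,\frac{dr}r>t^2\Big\}\Big|\le\frac{C(1+\mu(X))}t ,
\]
where $C$ depends only on $n$ and $L$.
\end{proposition}

We use one Euclidean result. For a finite measure $\nu$ on $\R^n$, let $A_\nu(a,s)$ be the supremum of $s^{-n-1}|\int\Psi\,d\nu|$ over the $1$-Lipschitz functions $\Psi$ that are supported in $\overline B(a,s)$ and satisfy $\int\Psi\,dz=0$. Then
\begin{equation}\label{4.1}
\Big|\Big\{a\in\R^n\,;\,\int_0^\infty A_\nu(a,s)^2\,\frac{ds}s>t^2\Big\}\Big|\le\frac{C\nu(\R^n)}t\quad\text{for } t>0.
\end{equation}
For absolutely continuous $\nu$, this is the weak $(1,1)$ inequality for Wilson's intrinsic square function \cite{Wi}. (Its conical form dominates the one above, because $A_\nu(a,s)\le CA_\nu(b,2s)$ when $|a-b|\le s$.) The general case follows by mollifying $\nu$ and using Fatou's lemma.

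\begin{proof}[Proof of Proposition \ref{t4.1}]
We first move everything to $\R^n$. Let $\{p_i\}$ be dense in $f(K)$, and extend each function $d(f(\cdot),p_i)$ to an $L$-Lipschitz function $u_i$ on $\R^n$. Set
\[
\rho(y,z)=\max\Big(\sup_i|u_i(y)-u_i(z)|,\ L^{-1}|y-z|\Big).
\]
This distance satisfies $L^{-1}|y-z|\le\rho(y,z)\le L|y-z|$, and it equals $d(f(y),f(z))$ on $K\times K$. Let $\delta(y)=\dist(y,f(K))$ for $y\in X$. Choose a Borel map $g:X\to K$ such that $d(y,f(g(y)))=\delta(y)$. Then
\begin{equation}\label{4.2}
|d(y,z)-\rho(g(y),g(z))|\le\delta(y)+\delta(z)\quad\text{for } y,z\in X .
\end{equation}

As in \cite{To15}, we project the mass and spread it at the scale of its distance to the piece. Let $\kappa_y$ be the measure with density $\chi_{\delta(y)}(\cdot-g(y))$ if $\delta(y)>0$, and the Dirac mass at $g(y)$ otherwise. Set $\nu=\int\kappa_y\,d\mu(y)$. The errors in this operation will be controlled by
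\[
T(a,s)=\int_{\{\delta>0\}}\min\Big(\frac{\delta(y)}s,\frac s{\delta(y)}\Big)\,
\frac{\1_{\{|g(y)-a|\le2L\max(s,\delta(y))\}}}{\max(s,\delta(y))^n}\,d\mu(y).
\]
By Fubini,
\begin{equation}\label{4.3}
\int_{\R^n}\int_0^\infty T(a,s)\,\frac{ds}s\,da\le C\mu(X).
\end{equation}

Call a norm $N$ admissible if $L^{-1}|\cdot|\le N\le L|\cdot|$. With $B=B(a,Ls)$, set
\begin{align*}
\Omega_N(a,s)={}&s^{-n-1}\int_B|\rho(a,z)-N(z-a)|\,dz\\
&+s^{-2n-1}\int_B\int_B|\rho(y,z)-N(z-y)|\,dy\,dz ,
\end{align*}
and let $\Omega(a,s)$ be the infimum over admissible norms. Apply Theorem \ref{t1.4} to the identity map from $\R^n$ to $(\R^n,\rho/L)$. For a cube $Q$, the norm $N=\max(LN_Q,L^{-1}|\cdot|)$ is admissible. It approximates $\rho$ at least as well as $LN_Q$, because $\rho(y,z)\ge L^{-1}|y-z|$. Take $Q=Q(b,4Ls)$, which contains $B(a,Ls)$ for all $a\in B(b,Ls)$. By Cauchy--Schwarz,
\[
\fint_{B(b,Ls)}\Omega(a,s)^2\,da\le C\beta(Q(b,4Ls))^2 .
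\]
Integrating in $b$ and $s$ and using \eqref{3.7}, we get
\begin{equation}\label{4.4}
\int_{B(0,1)}\int_0^2\Omega(a,s)^2\,\frac{ds}s\,da\le C .
\end{equation}

We claim that for $a\in K$, $x=f(a)$, $0<s\le2$, and $N$ admissible,
\begin{equation}\label{4.5}
\bG(\bX^{x,s},\bF_N)\le C\big[T(a,s)+A_\nu(a,Ls)+\Omega_N(a,s)\big].
\end{equation}
Write $T=T(a,s)$ and $A=A_\nu(a,Ls)$, and let $m_1=\varphi(d(x,\cdot)/s)\mu$. Its total mass $\|m_1\|$ is at least $\frac12\mu(B(x,s/2))\ge s^n/C$. It is carried by points $y$ such that $\delta(y)\le s$ and $|g(y)-a|\le2Ls$. So, by \eqref{4.2} and the coupling given by the graph of $g$,
\begin{equation}\label{4.6}
\bG\big(\bX^{x,s},(\R^n,\rho/s,g_\sharp\widehat m_1)\big)\le\frac2s\int\delta\,d\widehat m_1\le CT .
\end{equation}

Next we compare $g_\sharp m_1$ with a multiple of $m_2=\phi\,dz$, where $\phi=\varphi(\rho(a,\cdot)/s)$. Let $\nu_s$ be the image under $g$ of the restriction of $\mu$ to $\{\delta\le s\}$, and let $c=\int\chi_s(z-a)\,d\nu_s(z)$. Let $\psi$ be a $1$-Lipschitz function on $\R^n$ with $|\psi(a)|\le s$. By \eqref{4.2}, $|\varphi(d(x,y)/s)-\phi(g(y))|\le\delta(y)/s$. When $\delta(y)\le s$, this difference vanishes unless $|g(y)-a|\le2Ls$. Hence
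\begin{equation}\label{4.7}
\Big|\int\psi\,d(g_\sharp m_1)-\int\psi\phi\,d\nu_s\Big|\le Cs^{n+1}T .
\end{equation}
The function $\Psi=\psi\phi-(\int\psi\phi\,dz)\,\chi_s(\cdot-a)$ is $C$-Lipschitz, is supported in $\overline B(a,Ls)$, and has integral zero. Moreover,
\begin{equation}\label{4.8}
\int\psi\phi\,d\nu_s-c\int\psi\,dm_2=\int\Psi\,d\nu_s .
\end{equation}
If $\delta(y)\le s$, then $|\int\Psi\,d\kappa_y-\Psi(g(y))|\le C\delta(y)$. If $\delta(y)>s$, the cancellation of $\Psi$ gives $|\int\Psi\,d\kappa_y|\le Cs^{n+2}\delta(y)^{-n-1}$. In both cases the left side vanishes unless $|g(y)-a|\le2L\max(s,\delta(y))$. Therefore
\begin{equation}\label{4.9}
\Big|\int\Psi\,d\nu_s\Big|\le\Big|\int\Psi\,d\nu\Big|+Cs^{n+1}T\le Cs^{n+1}(A+T).
\end{equation}
By \eqref{4.7}--\eqref{4.9}, $|\int\psi\,d(g_\sharp m_1-cm_2)|\le Cs^{n+1}(A+T)$. The constant function $\psi=s$ shows that $\|m_1\|$ and $c\|m_2\|$ differ by at most $Cs^n(A+T)$. Now take $\psi$ with $\psi(a)=0$, so that $|\int\psi\,d\widehat m_2|\le Ls$, and divide by $\|m_1\|$. By Kantorovich duality,
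\begin{equation}\label{4.10}
\W_1(g_\sharp\widehat m_1,\widehat m_2)\le Cs(A+T).
\end{equation}

Finally let $m_3=\varphi(N(\cdot-a)/s)\,dz$. The measures $m_2$ and $m_3$ are carried by $B(a,Ls)$ and have mass comparable to $s^n$. The total variation of their difference is at most $s^n\Omega_N(a,s)$. So
\begin{equation}\label{4.11}
\W_1(\widehat m_2,\widehat m_3)\le Cs\,\Omega_N(a,s).
\end{equation}
The space $(\R^n,N/s,\widehat m_3)$ is a copy of $\bF_N$, and the diagonal coupling gives
\begin{equation}\label{4.12}
\bG\big((\R^n,\rho/s,\widehat m_3),\bF_N\big)\le C\,\Omega_N(a,s).
\end{equation}
The claim \eqref{4.5} follows from \eqref{4.6}, \eqref{4.10}--\eqref{4.12}, \eqref{1.1}, and the triangle inequality.

Apply \eqref{4.5} with $s=r$ and $s=2r$ and the same norm, and note that $\Omega_N(a,r)\le C\Omega_N(a,2r)$. Since $\alpha^\sharp\le4$, the term $T$ need not be squared, and we get
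\[
\alpha^\sharp(f(a),r)^2\le C\,\Omega(a,2r)^2+C\sum_{s\in\{r,2r\}}\big[T(a,s)+A_\nu(a,Ls)^2\big].
\]
The proposition follows from \eqref{4.1}, \eqref{4.3}, \eqref{4.4}, and Chebyshev's inequality, because $\nu(\R^n)=\mu(X)$.
\end{proof}

\section{Tangent spaces are flat}\label{S5}

In this section we prove Theorem \ref{t1.2}. We start with a comparison between the two notions of flatness.

\begin{lemma}\label{t5.1}
If $(X,d,\mu)$ is Ahlfors regular, then $\xi(x,r/2)\le C\alpha(x,r)^{1/(4n+3)}$ for $x\in X$ and $0<r<\diam X$, where $C$ depends only on $n$ and $C_0$.
\end{lemma}

\begin{proof}
Assume that $r=1$. It is enough to show that $\xi(x,1/2)\le C\varepsilon$ whenever $\varepsilon$ is small and $\alpha(x,1)<\varepsilon^{4n+3}$. Choose a norm $N$, and a coupling $\pi$ of $\bX^{x,1}$ and $\bF_N$ for which the integral in Definition \ref{t1.1} is less than $\varepsilon^{4n+3}$.

Say that $y\in B(x,1)$ and $y'\in B_N(0,1)$ are matched if
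\[
\pi\big(B(y,\varepsilon)\times B_N(y',\varepsilon)\big)\ge c\,\varepsilon^{2n+1}.
\]
For $y\in B(x,1-2\varepsilon)$, the ball $B(y,\varepsilon)$ has mass at least $C^{-1}\varepsilon^{n+1}$ in $\bX^{x,1}$. Since $B_N(0,1)$ is covered by $C\varepsilon^{-n}$ balls of radius $\varepsilon$, $y$ is matched with some point, provided that $c$ is small enough. In the same way, each point of $B_N(0,1-2\varepsilon)$ is matched with some point of $B(x,1)$. If $(y,y')$ and $(z,z')$ are matched pairs, integrating over the two products of balls gives
\begin{equation}\label{5.1}
|d(y,z)-N(y'-z')|\le4\varepsilon+c^{-2}\varepsilon^{-4n-2}\varepsilon^{4n+3}\le C\varepsilon .
\end{equation}

Let $x'$ be matched with $x$. By \eqref{5.1}, all of $B_N(0,1-2\varepsilon)$ lies within distance $1+C\varepsilon$ of $x'$, so $N(x')\le C\varepsilon$. For $y\in B(x,1/2)$, let $u(y)$ be a point matched with $y$. By \eqref{5.1} again, $u$ changes distances by at most $C\varepsilon$ and takes values in $B_N(0,1/2+C\varepsilon)$. Each $y'\in B_N(0,1/2-C\varepsilon)$ is matched with some $y\in B(x,1/2)$, and then $N(u(y)-y')\le C\varepsilon$. The map $(1-C\varepsilon)u$, with a larger $C$, shows that $\xi(x,1/2)\le C\varepsilon$.
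\end{proof}

Here is a consequence. Let $Y$ be an unbounded Ahlfors regular space, and write $\alpha_Y$ and $\gamma_Y$ for its numbers \eqref{1.2}. Then
\begin{equation}\label{5.2}
\begin{gathered}
\text{if $\alpha_Y(y,R)=0$ for some $y\in Y$ and all $R>0$,}\\
\text{then $Y$ is isometric to an $n$-dimensional normed space.}
\end{gathered}
\end{equation}
Indeed, the proof of Lemma \ref{t5.1} shows that $(Y,y)$ is a pointed Gromov--Hausdorff limit of $n$-dimensional normed spaces. These form a compact family by John's theorem, and $Y$ is proper.

The next lemma is the analogue of the self-similarity of tangent measures in \cite{ADT2}; see also \cite{LD}. We use the fact that the Lebesgue differentiation theorem holds for $\mu$ when \eqref{1.3} holds almost everywhere, since $\mu$ is then pointwise doubling \cite[Section 3.4]{HKST}.

\begin{lemma}\label{t5.2}
Let $\omega$ denote either $\alpha$ or $\gamma$. Suppose that for $\mu$-almost every $x$, \eqref{1.3} holds and $\int_0^1\omega(x,r)^2\,\frac{dr}r<\infty$. Then for $\mu$-almost every $x$, every tangent space $Y$ at $x$ is unbounded and Ahlfors regular, and $\omega_Y(y,R)=0$ for all $y\in Y$ and $R>0$.
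\end{lemma}

\begin{proof}
By Egorov's theorem, we can cover $\mu$-almost all of $X$ by countably many bounded Borel sets $F$ with the following two properties. First, $\int_0^\varepsilon\omega(x,r)^2\,\frac{dr}r$ tends to $0$ with $\varepsilon$, uniformly on $F$. Second, for some $\Lambda=\Lambda(F)$,
\begin{equation}\label{5.3}
\Lambda^{-1}r^n\le\mu(B(x,r))\le\Lambda r^n\quad\text{for } x\in F\text{ and } 0<r<\Lambda^{-1}.
\end{equation}

Let $x\in F$ be a density point of $F$, let $Y$ be a tangent space at $x$ along the radii $r_j$, and let $y\in Y$. In the common space, each ball centered at $y$ has rescaled mass bounded from below for $j$ large, while the part of this mass that comes from $X\setminus F$ tends to $0$. So there are points $x_j\in F$ that converge to $y$. Then \eqref{5.3} passes to the limit, and gives the first assertion.

For each $R>0$, the measure of $\bX^{x_j,Rr_j}$ converges weakly, inside a bounded set, to the measure of the blow-up of $Y$ at $(y,R)$. Hence it converges for $\W_1$, and by \eqref{1.1}, $\omega(x_j,Rr_j)$ tends to $\omega_Y(y,R)$. By Fatou's lemma, for every $M>0$,
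\[
\int_0^M\omega_Y(y,R)^2\,\frac{dR}R\le\liminf_{j\to\infty}\int_0^{Mr_j}\omega(x_j,r)^2\,\frac{dr}r=0 .
\]
Since $\omega_Y$ is continuous, it vanishes identically.
\end{proof}

We now recall the three results that we need.
\begin{itemize}
\item (Kirchheim \cite{Ki}) A Lipschitz image of a subset of $\R^n$ in a metric space is covered, up to an $\H^n$-null set, by countably many bi-Lipschitz images of compact subsets of $\R^n$.
\item (Bate \cite{Ba}) Let $F\subset X$ be a Borel set with $\H^n(F)<\infty$. Suppose that at $\H^n$-almost every $x\in F$, the measure $\H^n|_F$ has positive lower density and all its tangent spaces are isometric to $n$-dimensional normed spaces. Then $\H^n|_F$ is $n$-rectifiable.
\item (G. C. David and Le Donne \cite{DL}) A compact metric space of topological dimension $n$, with positive and finite $\H^n$ measure and positive lower density $\H^n$-almost everywhere, contains an $n$-rectifiable set of positive $\H^n$ measure.
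\end{itemize}

\begin{proof}[Proof of Theorem \ref{t1.2}]
Assume (a). The set where the upper density is infinite is $\H^n$-null, by the usual covering argument, and hence is $\mu$-null. By Kirchheim's theorem, $\mu$ is carried by countably many bi-Lipschitz images $f(K)$ of compact sets. The pull-back of $\mu|_{f(K)}$ to $K$ is absolutely continuous. Its density is positive almost everywhere with respect to itself, so the lower density of $\mu$ is positive $\mu$-almost everywhere on $f(K)$. This proves \eqref{1.3}.

After removing a $\mu$-null set, we split each $K$ into countably many compact sets of small diameter, on which the lower density bound is uniform. We rescale, restrict $\mu$ to a large ball, and let $t$ tend to infinity in Proposition \ref{t4.1}. This gives $\int_0^1\alpha^\sharp(x,r)^2\,\frac{dr}r<\infty$ for $\mu$-almost every $x$. Thus (b) holds, and so does the integral condition in (c). By Lemma \ref{t5.2} and \eqref{5.2}, the tangent spaces at almost every point are $n$-dimensional normed spaces. So (c) holds too.

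Conversely, assume (b) or (c). We claim that at $\mu$-almost every point, every tangent space $Y$ is isometric to an $n$-dimensional normed space. In case (b), this follows from Lemma \ref{t5.2} and \eqref{5.2}.

In case (c), Lemma \ref{t5.2} says that $Y$ is Ahlfors regular and $\gamma_Y=0$. By the countable sum theorem of dimension theory, some closed ball of $Y$ has topological dimension $n$. This ball is compact, and has positive lower density at almost all its points by the Lebesgue density theorem. By the theorems of David--Le Donne and Kirchheim, it contains a bi-Lipschitz image of a compact subset of $\R^n$ of positive measure. Proposition \ref{t4.1} then gives a point $y\in Y$ such that $\int_0^1\alpha_Y(y,R)^2\,\frac{dR}R<\infty$. But $\alpha_Y(y,R)=\alpha_Y(y,2R)$ for all $R$, because $\gamma_Y=0$. So $\alpha_Y(y,\cdot)$ vanishes, and the claim follows from \eqref{5.2}.

Now let $F$ be a bounded Borel set that satisfies \eqref{5.3}. Standard covering arguments give $\H^n|_F=w\mu$, where $w$ is bounded above and below by positive constants on $F$ and vanishes elsewhere. At every Lebesgue point $x\in F$ of $w$, the measure $\H^n|_F$ has positive lower density and the same tangent spaces as $\mu$. By Bate's theorem, $\H^n|_F$ is $n$-rectifiable, and hence so is $\mu|_F$. Countably many such sets cover $\mu$-almost all of $X$, and (a) follows.
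\end{proof}

\section{The Carleson estimate}\label{S6}

It remains to prove Theorem \ref{t1.3}. Let $(X,d,\mu)$ be Ahlfors regular. We use two more known results.
\begin{itemize}
\item (Schul \cite{Sc09}) In the definition of uniform rectifiability, the Lipschitz maps can be taken to be bi-Lipschitz, after changing $L$ and $\theta$.
\item (Bate, Hyde, and Schul \cite{BHS}) $X$ is uniformly rectifiable if and only if, for each $\varepsilon>0$, the estimate \eqref{1.4} holds with $\alpha^2$ replaced by $\1_{\{\xi>\varepsilon\}}$ and with a constant $C=C(\varepsilon)$.
\end{itemize}

Suppose that \eqref{1.4} holds. By Lemma \ref{t5.1}, and since $\xi$ is bounded, \eqref{1.4} also holds for $\xi^{8n+6}$. By Chebyshev's inequality and the second result above, $X$ is uniformly rectifiable.

Conversely, suppose that $X$ is uniformly rectifiable. It is enough to prove \eqref{1.4} for $\alpha^\sharp$. We use a John--Nirenberg argument, as in \cite{DS}. Take a system of Christ cubes on $X$ \cite{Ch}. Thus, up to null sets, we have nested partitions of $X$ into sets $Q$ whose sizes $\ell(Q)$ decrease geometrically from one generation to the next. Each $Q$ has diameter at most $\ell(Q)$ and contains a ball of radius $c\,\ell(Q)$. We only consider cubes with $\ell(Q)\le\diam X$. Set
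\[
S(x;s,t)=\int_s^t\alpha^\sharp(x,r)^2\,\frac{dr}r .
\]

We need two properties of $S$. First, there are constants $M$ and $\eta>0$ such that for every cube $Q$,
\begin{equation}\label{6.1}
\mu\big(\{x\in Q\,;\,S(x;0,\ell(Q))\le M\}\big)\ge\eta\,\mu(Q).
\end{equation}
To see this, take a ball $B(x_Q,R)\subset Q$ with $R=c\,\ell(Q)$. By Schul's theorem, it contains a bi-Lipschitz image $f(K)$ of a compact set $K\subset B(0,R)$ with $|K|\ge C^{-1}R^n$. Restrict $\mu$ to $B(x_Q,3R)$, which does not change $\alpha^\sharp(x,r)$ for $x\in f(K)$ and $r\le R$. Rescale so that $R=1$, and apply Proposition \ref{t4.1} with $t$ a large constant. We get $S(f(a);0,R)\le t^2$ for all $a$ in a subset of $K$ of measure at least $|K|/2$. The image of this subset has $\mu$-measure at least $C^{-1}R^n$. The scales between $R$ and $\ell(Q)$ contribute a bounded amount, and \eqref{6.1} follows.

Second, if $d(x,x')\le r$, the measures of $\bX^{x,r}$ and $\bX^{x',r}$ differ by at most $Cd(x,x')/r$ in total variation, because $\varphi$ is Lipschitz and $\mu$ is doubling. The same holds at the scale $2r$. Hence $|\alpha^\sharp(x,r)-\alpha^\sharp(x',r)|\le Cd(x,x')/r$, and
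\begin{equation}\label{6.2}
|S(x;\ell(Q),t)-S(x';\ell(Q),t)|\le C\quad\text{for } x,x'\in Q\text{ and } t\ge\ell(Q).
\end{equation}

Fix a cube $Q$. Let $\{Q_i\}$ be the maximal subcubes such that $S(x;\ell(Q_i),\ell(Q))>M$ for all $x\in Q_i$. By \eqref{6.1}, $\sum_i\mu(Q_i)\le(1-\eta)\mu(Q)$. By \eqref{6.2} applied to the parent of $Q_i$, and maximality, $S(x;\ell(Q_i),\ell(Q))\le M+C$ on $Q_i$. In the same way, $S(x;0,\ell(Q))\le M+C$ at almost every point of $Q\setminus\bigcup_iQ_i$.

Repeat the construction in each $Q_i$, and iterate. The cubes selected at step $j$ have total measure at most $(1-\eta)^j\mu(Q)$. Therefore
\[
\int_QS(x;0,\ell(Q))\,d\mu(x)\le(M+C)\sum_{j\ge0}(1-\eta)^j\mu(Q)\le C\mu(Q).
\]
Every ball of radius $R<\diam X$ is covered by a bounded number of cubes of size comparable to $R$. So \eqref{1.4} holds for $\alpha^\sharp$, and hence for $\alpha$ and $\gamma$. This completes the proof of Theorem \ref{t1.3}.

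\end{document}
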